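\documentclass[reqno]{amsart}
\usepackage{amssymb,tikz-cd,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{slogan}[theorem]{Slogan}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bit}[1]{\textbf{\textit{#1}}}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
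\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\RR}{\mathbb R}\newcommand{\EE}{\mathbb E}\newcommand{\fB}{\mathfrak B}
\newcommand{\uno}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newcommand{\Cat}{\mathsf{Cat}}\newcommand{\Mod}{\mathsf{Mod}}\newcommand{\Fun}{\mathsf{Fun}}
\newcommand{\Zig}{\mathsf{Zig}}\newcommand{\Inj}{\mathsf{Inj}}\newcommand{\Emb}{\mathsf{Emb}}
\newcommand{\Imm}{\mathsf{Imm}}\newcommand{\Fr}{\mathsf{Fr}}\newcommand{\Map}{\mathsf{Map}}
\newcommand{\Mfld}{\mathsf{Mfld}}\newcommand{\End}{\mathsf{End}}\newcommand{\adj}{\mathsf{adj}}
\newcommand{\PrL}{\mathsf{Pr}^{\mathsf L}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\coend}{coend}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Factorization homology of enriched $(\infty,n)$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n$ and every presentably symmetric monoidal $\infty$-category $\cV$, we construct the factorization homology of $\cV$-enriched $(\infty,n)$-categories with adjoints over framed $n$-manifolds. It generalizes both topological Hochschild homology and the factorization homology of $\EE_n$-algebras. For spectral enrichment, it carries a Frobenius map for each cyclic cover of prime degree. The construction is an explicit state sum, and it does not use the cobordism hypothesis.
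\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Linear invariants from higher categories}

Factorization homology attaches to an $\EE_n$-algebra $A$ and a framed $n$-manifold $M$ an object $\int_MA$ on which the framed diffeomorphisms of $M$ act \cite{HA,AF15}. In a topological field theory, $A$ consists of the point operators. The operators of all dimensions form an $(\infty,n)$-category with adjoints, and in the theories of interest its $n$-morphisms form vector spaces, chain complexes or spectra.

Ayala--Francis--Rozenblyum integrate unenriched higher categories for $n\le 2$, and obtain spaces \cite{AFR}. Ayala--Francis--Mazel-Gee--Rozenblyum integrate enriched categories for $n=1$, and propose their construction as the model for an enriched theory in all dimensions \cite{AFMR}. We construct such a theory.

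Fix a presentably symmetric monoidal $\infty$-category $\cV$. Put $\Cat_0(\cV)=\cV$, and let $\Cat_{k+1}(\cV)$ consist of the categories enriched in $\Cat_k(\cV)$. An object $\cC\in\Cat_n(\cV)$ is a \bit{$\cV$-enriched $(\infty,n)$-category}. It \bit{has adjoints} if for $0<k<n$ each of its $k$-morphisms has a left and a right adjoint.

Choose a set $S$ of objects of $\cC$ that meets every equivalence class. Let $\cM_k(S)$ be the $\infty$-category of framed $k$-manifolds with ends labeled by $S$, and framed embeddings with labeled complements (\S\ref{ss:labels}). A \bit{rectilinear} $k$-manifold is a manifold immersed in $\RR^k$ that is a finite union of open boxes. We will see that every framed manifold in $\cM_k(S)$ without closed components is equivalent to one. The horizontal slices of a rectilinear manifold $U$ change only at finitely many heights $t_1<\dots<t_m$. Write $U_j$ for the slice at height $t_j$, and $U_{j,j+1}$ for the slice between $t_j$ and $t_{j+1}$. There are embeddings $U_j\to U_{j,j+1}\leftarrow U_{j+1}$.

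\begin{maintheorem}\label{A}
Let $\cC$ be a $\cV$-enriched $(\infty,n)$-category with adjoints. For each $0\le k\le n$ there is a symmetric monoidal functor
\[
\int_{(-)}\cC\colon\cM_k(S)\longrightarrow\Cat_{n-k}(\cV)
\]
whose values have adjoints. These functors are determined by the following properties.
\begin{enumerate}
\item \textup{(Point)} The value on a point is $\cC$, and the inclusion $\emptyset\to\mathrm{pt}$ labeled by $x\in S$ selects the object $x$.
\item \textup{(Slicing)} For $k\ge1$ there is an equivalence of symmetric monoidal functors of the rectilinear $k$-manifold $U$,
\[
\int_U\cC\;\simeq\;\coend_{x_j\in\int_{U_j}\cC}\ \bigotimes_{j=1}^{m-1}\hom_{\int_{U_{j,j+1}}\cC}(x_j,x_{j+1}).
\]
\item \textup{(Puncturing)} For $k\ge1$ and $M$ closed, the canonical map
\[
\colim_{\Pi}\int_{M\smallsetminus\Pi}\cC\longrightarrow\int_M\cC
\]
is an equivalence. The colimit is over the poset of $S$-labeled finite subsets $\Pi\subset M$ that meet every component.
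\end{enumerate}
If $M$ is closed, then $\int_M\cC$ does not depend on $S$. It is natural in $\cC$, and the framed diffeomorphism group of $M$ acts on it.
\end{maintheorem}

For $k=n$ the values lie in $\cV$. The value on $\RR^n$, labeled at infinity by $x$, is the object $\End^n(x)$ of $n$-fold endomorphisms of $x$. As an example with $n=3$, a rigid braided monoidal dg category gives a chain complex for every closed framed $3$-manifold, with a coherent action of framed diffeomorphisms.

\subsection{Hochschild homology and Frobenius maps}

Theorem \ref{A} unifies the two existing linear theories.

\begin{maintheorem}\label{B}
\begin{enumerate}
\item For $n=1$, the object $\int_{S^1}\cC$ with its circle action is the enriched factorization homology, in the sense of \cite{AFMR}, of $\cC$ flagged by $S$. For spectral enrichment it is therefore $\mathsf{THH}(\cC)$.
\item If $\cC=\fB^nA$ is the deloop of an $\EE_n$-algebra in $\cV$, then $\int_M\cC\simeq\int_MA$, naturally in $M$.
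\end{enumerate}
\end{maintheorem}

The main motivation of \cite{AFMR} is the cyclotomic structure on $\mathsf{THH}$, whose Frobenius maps come from the self-covers of the circle \cite{AMR,NS}. These maps exist in all dimensions.

\begin{maintheorem}\label{C}
Let $\cC$ be a spectrally enriched $(\infty,n)$-category with adjoints. For each principal $C_p$-bundle $\widetilde M\to M$ over an object of $\cM_n(S)$ there is a map
\[
\int_M\cC\longrightarrow\Big(\int_{\widetilde M}\cC\Big)^{tC_p},
\]
natural in $\cC$ and in the bundle. For $M=\RR^n$ it is the Tate diagonal of $\End^n(x)$.
\end{maintheorem}

\subsection{The construction}

The slicing formula can be read as an inductive definition of an object $Z(U)$ for each rectilinear $U$. This needs no adjoints. If $\cC$ is the deloop of a monoidal $\cV$-category and $U$ is a square with a hole, it gives
\[
Z(U)\simeq\coend_{x,y}\ \hom(\uno,x\otimes y)\otimes\hom(x\otimes y,\uno).
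\]
The problem is to show that $Z(U)$ depends only on the underlying framed manifold, coherently in families. The usual approach to such problems is to analyze families of Morse functions with arbitrarily many parameters \cite{Lur09}. We use a different one.

\begin{slogan}
Invariance of the state sum is a \bit{property}, which the h-principle turns into a \bit{structure}.
\end{slogan}

Rectilinear manifolds form an ordinary category: they are the $n$-fold zigzags of finite sets and injections. The state sum is a functor on this category. The property to check is that it inverts the \emph{elementary expansions}, which add a cell together with one of its facets. In dimension $k$, this follows from a Beck--Chevalley condition in dimension $k-1$. That condition follows in turn from invariance in dimension $k-1$ and the existence of adjoints.

We then show that inverting the elementary expansions produces the $\infty$-category of open framed manifolds. The only deep geometric input is the h-principle for immersions.

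\subsection{Miscellaneous remarks}

\begin{remark}
The closest earlier work is as follows. Ayala--Francis conjectured an unenriched theory with adjoints on stratified manifolds \cite{AF17}. They have announced an enriched theory for rigid $\EE_{n-1}$-monoidal $(\infty,1)$-categories, based on their $1$-dimensional tangle hypothesis \cite{AF24}; see \cite{CFG,Bai}. Blob homology \cite{MW} exists in all dimensions, but its input is a disk-like category, on which homeomorphisms of disks are already required to act. Bai axiomatizes derived skein modules of $3$-manifolds, without an action of diffeomorphisms, and identifies enriched factorization homology as the theory that should supply one \cite{Bai}. Frobenius maps for general covering spaces were known for commutative ring spectra \cite{BCD}.
\end{remark}

\begin{remark}
Several of our tools have precedents. Gluing by coends is familiar from skein theory \cite{Wal}. Zigzags model adjoints in \cite{DPP,RR}, and iterated zigzags model higher diagrams in \cite{RV}. Lemma \ref{interchange} rests on the principle that adjoints of module functors over a rigid category are module functors \cite[Chapter 1]{GR}. Lemma \ref{digital} is a form of discrete Morse theory \cite{For}. The passage from discrete to topological categories of embeddings goes back to Segal and McDuff \cite{Seg,McD}; see also \cite[Proposition 2.19]{AF15}.
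\end{remark}

\begin{remark}
We do not treat stratified manifolds, other tangential structures, or gluing along closed hypersurfaces. In particular, we do not prove the conjecture of \cite{AF17}. Nor do we compare our theory with blob homology, or with \cite{AFR} for $n=2$.
\end{remark}

\subsection{Outline}
\begin{itemize}
\item In \S\ref{s:enr} we recall modules over enriched categories and prove two lemmas about adjoints.
\item In \S\ref{s:sum} we define the state sum and prove that it inverts elementary expansions.
\item In \S\ref{s:rect} we pass from rectilinear manifolds to framed manifolds.
\item In \S\ref{s:fact} we prove Theorems \ref{A} and \ref{B}.
\item In \S\ref{s:frob} we prove Theorem \ref{C}.
\item Appendix \ref{s:app} contains a lemma on \'etale covers.
\end{itemize}

\subsection{Notation and conventions}
\begin{enumerate}
\item ``Category'' means $\infty$-category, unless we say ``ordinary''. Colimits of spaces are homotopy colimits.
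\item The symbols $\cV$ and $\cW$ denote presentably symmetric monoidal categories, and $\uno$ denotes a monoidal unit.
\item Manifolds are smooth. A manifold is \emph{open} if it has no closed component.
\item The \emph{2-out-of-6 property} says that if $gf$ and $hg$ are equivalences, then so are $f$, $g$ and $h$.
\end{enumerate}

\section{Recollections on enriched categories}\label{s:enr}

This section collects the enriched category theory that we need. Adjoints enter the paper only through the two lemmas of \S\ref{ss:adj}.

\subsection{Modules and exact squares}

Write $\Cat(\cW)$ for the category of small univalent $\cW$-enriched categories, and $\iota\cD$ for the space of objects of $\cD$. Write $\Mod(\cD)$ for the category of right $\cD$-modules, i.e.\ of enriched functors $\cD\to\cW$. We use the following facts \cite{GH,Hin20,Hei,RZ}.
\begin{enumerate}
\item[(M1)] The category $\Cat(\cW)$ is presentably symmetric monoidal. The functor $\Mod\colon\Cat(\cW)\to\Mod_\cW(\PrL)$ is symmetric monoidal and preserves colimits. It is natural for colimit-preserving symmetric monoidal functors $\cW\to\cW'$.
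\item[(M2)] For $f\colon\cD\to\cD'$, the functor $f_!=\Mod(f)$ has a right adjoint $f^*$, given by restriction, which is $\cW$-linear and preserves colimits. The representable modules generate $\Mod(\cD)$ under colimits and the action of $\cW$.
\item[(M3)] The colimit-preserving $\cW$-linear functors $\Mod(\cD)\to\cW$ are equivalent to left $\cD$-modules $\psi$, by $\psi\mapsto(-)\otimes_\cD\psi$. The coend $\varphi\otimes_\cD\psi$ is the realization of the bar construction
\[
[p]\longmapsto\colim_{x_0,\dots,x_p\in\iota\cD}\varphi(x_0)\otimes\hom(x_0,x_1)\otimes\dots\otimes\hom(x_{p-1},x_p)\otimes\psi(x_p).
\]
\end{enumerate}

\begin{definition}
A commutative square
\[
\begin{tikzcd}
\cD\arrow{r}{j}\arrow{d}[swap]{v}&\cD'\arrow{d}{v'}\\
\cE\arrow{r}{l}&\cE'
\end{tikzcd}
\]
in $\Cat(\cW)$ is \bit{exact} if both of the mates $v_!j^*\to l^*v'_!$ and $j_!v^*\to v'^*l_!$ are equivalences.
\end{definition}

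\begin{observation}\label{exact}
Exact squares are closed under pasting. A square with two parallel equivalences is exact. By (M1) and (M2), so is the square obtained as the tensor product of two functors.
\end{observation}

\subsection{Adjoints}\label{ss:adj}

Let $\Cat_k^\adj(\cV)\subset\Cat_k(\cV)$ be the full subcategory of objects with adjoints. For $k\le1$ this is everything. For $k\ge2$, an object has adjoints if and only if its hom-objects do and every $1$-morphism of its underlying $2$-category has both adjoints.

\begin{lemma}\label{closure}
The subcategory $\Cat_k^\adj(\cV)$ contains the unit, and is closed under tensor products and colimits.
\end{lemma}

\begin{proof}
We show by induction that it contains the unit, is closed under tensor products, and is coreflective. Let $k\ge2$. Up to equivalence, the objects and $1$-morphisms of $\cD\otimes\cE$ are pairs, and its hom-objects are tensor products of hom-objects. So $\cD\otimes\cE$ has adjoints if $\cD$ and $\cE$ do. The unit is treated in the same way.

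The coreflection onto $\Cat_{k-1}^\adj(\cV)$ is lax monoidal, and it does not change maps out of the unit. Applied to hom-objects, it therefore coreflects $\Cat_k(\cV)$ onto the objects whose hom-objects have adjoints. Let $\cD$ be such an object. Consider the $1$-morphisms $f$ of $\cD$ that belong to a doubly infinite chain of adjunctions $\cdots\dashv f_{-1}\dashv f\dashv f_1\dashv\cdots$. They contain the equivalences and are closed under composition. So the full subcategories of the hom-objects that they span form a subcategory $\cD'\subset\cD$. This has adjoints, and any functor to $\cD$ from an object with adjoints factors uniquely through it.
\end{proof}

\begin{lemma}\label{interchange}
Let $\cD$ be a $\Cat(\cW)$-enriched category in which every $1$-morphism has both adjoints. Let $\alpha\colon\varphi\to\varphi'$ be a map of right $\cD$-modules, and $\beta\colon\psi\to\psi'$ a map of left $\cD$-modules. Then the following square in $\Cat(\cW)$ is exact.
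\[
\begin{tikzcd}
\varphi\otimes_\cD\psi\arrow{r}{\alpha}\arrow{d}[swap]{\beta}&\varphi'\otimes_\cD\psi\arrow{d}{\beta}\\
\varphi\otimes_\cD\psi'\arrow{r}{\alpha}&\varphi'\otimes_\cD\psi'
\end{tikzcd}
\]
\end{lemma}

\begin{proof}
By symmetry, it suffices to treat the mate formed with $\alpha^*$. Let $\cA\subset\Fun([1],\PrL)$ be the following subcategory. Its objects are the functors with a colimit-preserving right adjoint. Its morphisms are the squares whose mate with respect to these right adjoints is an equivalence. Adjointable diagrams of categories are closed under limits \cite[Corollary 4.7.4.18]{HA}. Passing to right adjoints, we see that $\cA$ has colimits and that its inclusion preserves them. We say that a square of $\cW$-categories is a morphism of $\cA$ if its image under $\Mod$ is.

We claim that for $x,y\in\cD$ the action square $\alpha_x\otimes\hom(x,y)\to\alpha_y$ is a morphism of $\cA$. Its mate is a transformation between colimit-preserving $\cW$-linear functors on $\Mod(\varphi'(x))\otimes\Mod(\hom(x,y))$. By (M2), we may test it after fixing a representable module in the second factor, that is, a $1$-morphism $f\colon x\to y$. It then becomes the mate
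\[
\varphi(f)_!\,\alpha_x^*\longrightarrow\alpha_y^*\,\varphi'(f)_! .
\]
Since $f$ has both adjoints, one of them, say $g$, induces left adjoints $\varphi(g)_!\dashv\varphi(f)_!$ and $\varphi'(g)_!\dashv\varphi'(f)_!$. The displayed map is obtained by passing to right adjoints from a map $\varphi'(g)_!\alpha_{y!}\to\alpha_{x!}\varphi(g)_!$. Because $\alpha$ is a map of modules, the latter is the naturality equivalence of $\alpha$ at $g$. This proves the claim.

By (M3), the arrow $\alpha\otimes_\cD\psi$ is the realization of a simplicial object whose terms are colimits of arrows $\alpha_{x_0}\otimes\hom(x_0,x_1)\otimes\dots\otimes\psi(x_p)$. Its zeroth face maps are morphisms of $\cA$, by the claim. So are its other structure maps and the maps induced by $\beta$, because each is built from tensor products of some $\alpha_x$ with a functor. As $\Mod$ preserves colimits, $\alpha\otimes_\cD\psi\to\alpha\otimes_\cD\psi'$ is a morphism of $\cA$.
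\end{proof}

\section{The state sum}\label{s:sum}

We first contract a zigzag of $\cW$-categories to an object of $\cW$, in \S\ref{ss:zig}. Iterating this gives the state sum, in \S\ref{ss:iter}. Its invariance is proved in \S\ref{ss:inv}.

\subsection{Zigzags}\label{ss:zig}

\begin{notation}
A nonempty finite subset $\Gamma\subset\RR$ cuts $\RR$ into points and open intervals. These form a poset $P_\Gamma$, in which each point is less than the two adjacent intervals. For a symmetric monoidal category $\cK$, consider the category of functors $P_\Gamma\to\cK$ whose values on the two unbounded intervals are identified with the unit. Let $\Zig(\cK)$ be the filtered colimit of these categories as $\Gamma$ grows. It is symmetric monoidal, and it is natural for symmetric monoidal functors of $\cK$.
\end{notation}

\begin{construction}\label{contract}
Let $\cE\to\Cat(\cW)$ be the cocartesian fibration classified by $\Mod$. Its objects are pairs $(\cD,\varphi)$ with $\varphi\in\Mod(\cD)$. It is also a cartesian fibration, by (M2). By (M1) and (M2), it is a symmetric monoidal functor, and both the cocartesian and the cartesian arrows are closed under tensor products.

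Call a functor $P_\Gamma\to\cE$ \bit{horizontal} if it takes the arrows that point to the right to cocartesian arrows, and the arrows that point to the left to cartesian arrows. The full subcategory of $\Fun([1],\cE)$ on the cocartesian arrows is equivalent to $\Fun([1],\Cat(\cW))\times_{\Cat(\cW)}\cE$, by evaluation at the source. The dual statement holds for cartesian arrows. Proceeding one arrow at a time, we obtain an equivalence
\[
\Fun^{\mathsf{hor}}(P_\Gamma,\cE)\xrightarrow{\ \simeq\ }\Fun(P_\Gamma,\Cat(\cW))\times_{\Cat(\cW)}\cE
\]
by evaluation at the leftmost interval. It is symmetric monoidal and compatible with enlarging $\Gamma$. Take the horizontal lift that begins at the unit of $\cE$, and evaluate it at the rightmost interval. This defines a symmetric monoidal functor
\[
\langle-\rangle\colon\Zig(\Cat(\cW))\longrightarrow\Mod(\uno)=\cW .
\]
\end{construction}

\begin{observation}\label{props}
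The following can be read off from the construction.
\begin{enumerate}
\item The object $\langle\cD_\bullet\rangle$ is obtained from $\uno$ by applying $f_!$ or $f^*$ for each arrow $f$ in turn. Write $\cD_j$ for the values on the points of $\Gamma$, and $\cD_{j,j+1}$ for the values on the bounded intervals. Then
\[
\langle\cD_\bullet\rangle\simeq\coend_{x_j\in\cD_j}\ \bigotimes_j\hom_{\cD_{j,j+1}}(x_j,x_{j+1}).
\]
A map of zigzags induces the pasting of its squares, where those over left-pointing arrows are replaced by their mates.
\item The functor $\langle-\rangle$ is unchanged by inserting identity arrows, at an interval or at a point.
\item Cut a zigzag at a position where its value is $\cD$. The left half determines a right $\cD$-module $\varphi$. The right half determines a functor $\Mod(\cD)\to\cW$. This preserves colimits, and it is $\cW$-linear because tensoring with $\cW\subset\cE$ preserves horizontal functors. So it is a left $\cD$-module $\psi$. With $\cD$ fixed, we have $\langle\cD_\bullet\rangle\simeq\varphi\otimes_\cD\psi$, naturally in the two halves.
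\item The functor $\langle-\rangle$ is natural for colimit-preserving symmetric monoidal functors $\cW\to\cW'$, since change of enrichment commutes with $f_!$ and $f^*$.
\end{enumerate}
\end{observation}

\subsection{Iterated zigzags}\label{ss:iter}

\begin{notation}
Let $S$ be a set. Let $\Inj(S)$ be the ordinary category of finite sets and injections $I\to I'$ equipped with a labeling $I'\smallsetminus I\to S$. Under disjoint union, it is the free symmetric monoidal category on one object with an $S$-indexed family of maps from the unit. Put
\[
\cR_k(S):=\Zig^k(\Inj(S)).
\]
When $S$ is a point, we omit it from the notation.
\end{notation}

A \bit{grid} on $\RR^k$ is a tuple $(\Gamma_1,\dots,\Gamma_k)$, and $P=\prod_iP_{\Gamma_i}$ is the face poset of its open cells. Up to refinement of the grid, an object of $\cR_k(S)$ is a functor $U\colon P\to\Inj(S)$ that is empty on the unbounded cells. Its \bit{slices} are its values as a zigzag in $\cR_{k-1}(S)$, taken in the last coordinate.

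The \bit{cells} of $U$ over $\sigma\in P$ are the elements of $U(\sigma)$. For $\tau\le\sigma$, a cell over $\tau$ is a \bit{face} of its image in $U(\sigma)$. A set of cells is \bit{closed} if it is closed under taking faces, and \bit{open} if its complement is closed. A morphism $U\to U'$ identifies $U$ with an open subset of $U'$.

\begin{observation}\label{intermediate}
Factorizations of morphisms lift uniquely along $\Inj(S)\to\Inj$. Hence a morphism $U\to U'$ of $\cR_k(S)$ determines a functor to $\cR_k(S)$ from the poset of open subsets of $U'$ that contain $U$.
\end{observation}

\begin{definition}\label{statesum}
Let $\cC\in\Cat_n(\cV)$, and let $S\to\iota\cC$ be a map from a set. For $0\le k\le n$, the \bit{state sum} is the symmetric monoidal functor
\[
Z^k\colon\cR_k(S)\longrightarrow\Cat_{n-k}(\cV)
\]
defined as follows. The functor $Z^0$ is $I\mapsto\cC^{\otimes I}$, determined by the maps $x\colon\uno\to\cC$ for $x\in S$. Inductively, $Z^{k+1}=\langle-\rangle\circ\Zig(Z^k)$.
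\end{definition}

\begin{observation}\label{hasadj}
If $\cC$ has adjoints, then so does every value of $Z^k$. Indeed, by Observation \ref{props}(1) and (M3), each value of $Z^{k+1}$ is an iterated colimit of tensor products of hom-objects of values of $Z^k$. So Lemma \ref{closure} applies.
\end{observation}

\subsection{Invariance}\label{ss:inv}

\begin{definition}
Let $U\to U'$ be a morphism of $\cR_k(S)$.
\begin{enumerate}
\item It is an \bit{elementary expansion} in direction $i$ if, for some grid, $U'\smallsetminus U$ consists of a cell and one of its facets, and these differ in the $i$th coordinate.
\item Suppose that $U'\smallsetminus U=A\sqcup B$ with $A$ and $B$ closed in $U'$. Then $U$, $U\cup A$, $U\cup B$ and $U'$ form a \bit{disjoint square}.
\end{enumerate}
\end{definition}

\begin{theorem}\label{invariance}
Suppose that $\cC\in\Cat_n(\cV)$ has adjoints.
\begin{enumerate}
\item[$(\mathrm I_k)$] For $0\le k\le n$, the functor $Z^k$ inverts elementary expansions.
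\item[$(\mathrm E_k)$] For $0\le k<n$, the functor $Z^k$ takes disjoint squares to exact squares.
\end{enumerate}
\end{theorem}

\begin{proof}
Statement $(\mathrm I_0)$ is vacuous. Statement $(\mathrm E_0)$ holds by Observation \ref{exact}, since the image of a disjoint square is a tensor product of two functors. Let $k\ge1$.

\emph{Step 1: $(\mathrm I_{k-1})$ and $(\mathrm E_{k-1})$ imply $(\mathrm I_k)$.}
An elementary expansion in a direction $i<k$ changes a single slice, by an elementary expansion. So $Z^k$ inverts it, by $(\mathrm I_{k-1})$.

An elementary expansion in direction $k$ adds cells $\rho\times\{t\}$ and $\rho\times(t,t')$, or the mirror image of these. The part of the zigzag that changes is
\[
\begin{tikzcd}
U_-\arrow[equal]{d}&U_t\arrow{l}\arrow{r}{v}\arrow{d}{j}&U_+\arrow{d}{l}&U_{t'}\arrow{l}[swap]{w}\arrow[equal]{d}\\
U_-&U'_t\arrow{l}[swap]{u}\arrow{r}{v'}&U'_+&U_{t'}\arrow{l}
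\end{tikzcd}
\]
The middle square is disjoint. Indeed, $U'_+\smallsetminus U_t$ is the disjoint union of $\{\rho\}=U'_+\smallsetminus U_+$ and $U'_+\smallsetminus U'_t$, and both are closed. Apply $Z^{k-1}$, keeping the same names for the maps. By Observation \ref{props}(1), this part of the zigzag contributes the transformation
\[
w^*\,v_!\,j^*\,u^*\longrightarrow w^*\,l^*\,v'_!\,u^*
\]
induced by a mate of the middle square. This is an equivalence by $(\mathrm E_{k-1})$. The mirror image uses the other mate.

\emph{Step 2: $(\mathrm I_k)$ implies $(\mathrm E_k)$, for $k<n$.}
Add the cells of $A$, and those of $B$, one at a time in order of decreasing dimension. This decomposes any disjoint square into disjoint squares in which $A$ and $B$ are single cells, so we may assume that they are. If one of them lies over a point in the last coordinate, stretch that point into a closed interval by inserting identity arrows. By Observation \ref{props}(2), this does not change the image of the square. We now have
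\[
A=a\times I,\qquad B=b\times J,
\]
where each of $I$ and $J$ is an open or closed interval of positive length.

Choose distinct interior points $x\in I$ and $y\in J$, and a small $\delta>0$. Define open subsets $A^0\subset A^1$ of $A$ by
\[
(A^0,A^1)=
\begin{cases}
\big(a\times(I\smallsetminus\{x\}),\ A\big)&\text{if $I$ is closed},\\
\big(\emptyset,\ a\times(x-\delta,x+\delta)\big)&\text{if $I$ is open}.
\end{cases}
\]
Put $A^{-1}=\emptyset$ and $A^2=A$. Define $B^{-1}\subset B^0\subset B^1\subset B^2$ in the same way, using $y$. The open sets $U\cup A^i\cup B^j$ divide our square into nine squares, by Observation \ref{intermediate}.

Each of the inclusions $A^{-1}\subset A^0$ and $A^1\subset A^2$ is either an equality, or adds the product of $a$ with two half-open intervals. So they induce composites of elementary expansions, and the same holds for $B$. By $(\mathrm I_k)$ and Observation \ref{exact}, the eight outer squares become exact.

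In the central square, the added sets $A^1\smallsetminus A^0$ and $B^1\smallsetminus B^0$ lie over small neighborhoods of $x$ and $y$. Cut at a height $t$ between these. All four objects have the same slice there. Its image $\cD$ under $Z^{k-1}$ is an $(n-k+1)$-category with adjoints, by Observation \ref{hasadj}, and $n-k+1\ge2$. One direction of the square changes only the left half of the zigzag, and the other changes only the right half. By Observation \ref{props}(3), the image of the square has the form considered in Lemma \ref{interchange}. So it is exact.
\end{proof}

\section{Rectilinear manifolds}\label{s:rect}

Our goal here is Theorem \ref{localization}, by which a functor on $\cR_n(S)$ that inverts elementary expansions is an invariant of open framed manifolds. Throughout the section, $n\ge1$.

\subsection{Framed manifolds with labeled ends}\label{ss:labels}

A \bit{collar function} on a manifold $M$ is a proper smooth function $f\colon M\to[0,\infty)$ with no critical values in $[1,\infty)$. A \bit{core} of $M$ is a subset $\{f\le2\}$ for such an $f$. Let $\Mfld_n$ be the category of $n$-manifolds that have a core, whose mapping spaces are the spaces of embeddings with the weak $C^\infty$ topology. Its equivalences are the \bit{isotopy equivalences}. The inclusion of the interior of a core is one. Trivializations of tangent bundles form a presheaf $\Fr$ on $\Mfld_n$, and we write $\cM_n\to\Mfld_n$ for the corresponding right fibration.

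\begin{definition}
A \bit{labeling} of $M$ is a map from its set of ends to $S$. Let $e\colon M\to M'$ be an embedding between labeled manifolds, and $N$ a core of $M$. A \bit{labeling} of $e$ is a locally constant function $M'\smallsetminus e(N)\to S$ that restricts to the given labelings of the ends of $M$ and of $M'$.
\end{definition}

This notion is independent of $N$. By isotopy extension, the labeled embeddings form a covering space of $\Emb(M,M')$. Labelings compose by gluing, so we obtain a topological category $\Mfld_n(S)$. It is symmetric monoidal under disjoint union.

An embedding determines a cospan of finite sets, from the ends of $M$ and of $M'$ to $\pi_0(M'\smallsetminus e(N))$. This is compatible with composition and isotopy, and an invertible cospan consists of bijections. So $\Mfld_n(S)\to\Mfld_n$ is a conservative isofibration. We put
\[
\cM_n(S):=\cM_n\times_{\Mfld_n}\Mfld_n(S),
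\]
and write $\cM_n^\circ(S)$ for the full subcategory of open manifolds. In dimension $0$ we put $\cM_0(S)=\Inj(S)$.

\begin{definition}
An \bit{immersed manifold} is a Hausdorff $n$-manifold $\Omega$ with a local diffeomorphism $g\colon\Omega\to\RR^n$. A \bit{box} in $\Omega$ is an open subset that $g$ maps diffeomorphically onto a product of bounded open intervals. We call $\Omega$ \bit{rectilinear} if it is a finite union of boxes.
\end{definition}

\begin{observation}\label{realization}
The category of rectilinear manifolds and embeddings over $\RR^n$ is equivalent to $\cR_n$. Given $U$, choose a grid adapted to its boxes. Over each cell $\sigma$, the manifold $U$ is a finite disjoint union of copies of $\sigma$; let $U(\sigma)$ be the set of these. Each copy extends uniquely over the open star of $\sigma$. This gives the maps $U(\sigma)\to U(\sigma')$, which are injective because $U$ is Hausdorff. Conversely, an object of $\cR_n$ is realized by gluing open stars.

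A rectilinear manifold is open, and $g$ frames it. It also has a core. To see this, extend the function $\prod_i(x_i-a_i)^2(b_i-x_i)^2$ on each of finitely many covering boxes by zero, and let $h$ be the sum. Then $h$ is positive, $C^1$ and piecewise polynomial, so it has finitely many critical values. The sets $\{h\ge c\}$ with $c>0$ are compact. So a smoothing of a small multiple of $1/h$ is a collar function. We obtain a symmetric monoidal functor $\cR_n\to\cM_n^\circ$.
\end{observation}

\begin{notation}
Fix a grid for $U$, and a small $\eps>0$. For $x\in U$, let $\tau(x)\in P$ be the smallest cell that meets the closed cube of radius $\eps$ about $g(x)$. Let $U^\eps\subset U$ consist of the points $x$ whose cell has a face over $\tau(x)$.
\end{notation}

\begin{lemma}\label{shrink}
The subsets $U^\eps$ are rectilinear and relatively compact, and they exhaust $U$ as $\eps\to0$. The inclusion $U^\eps\subset U$ is a composite of elementary expansions.
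\end{lemma}

\begin{proof}
A point of $U^\eps$ lies in the open star of a cell of $U$, at distance at least $\eps$ from its boundary. This gives relative compactness, and exhaustion is clear.

The set $U^\eps$ is obtained from $U$ by the following operation in each coordinate in turn. For every grid value $t$, replace the slices over $[t-\eps,t+\eps]$ by the slice at $t$. This operation removes sets of the form $\rho\times(t,t+\eps]$ and $\rho\times[t-\eps,t)$. Restoring them in order of decreasing dimension is a sequence of elementary expansions.
\end{proof}

\begin{lemma}\label{labels}
There is a symmetric monoidal equivalence $\cR_n(S)\simeq\cR_n\times_{\cM_n^\circ}\cM_n^\circ(S)$.
\end{lemma}

\begin{proof}
A lift of $U\colon P\to\Inj$ to $\Inj(S)$ assigns a label to each pair $(\tau,s)$, where $s$ is a cell over some $\sigma\ge\tau$ that has no face over $\tau$. The set $\{x\in s:\tau(x)=\tau\}$ is nonempty and connected, and these sets partition $U\smallsetminus U^\eps$. Compatibility of the labels with composition says exactly that adjacent sets have the same label. So the lifts are the locally constant functions $U\smallsetminus U^\eps\to S$. This holds for every small $\eps$, so by Lemma \ref{shrink} the lifts are the labelings of the ends of $U$.

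In the same way, the lifts of a morphism $U\to U'$ are the locally constant functions on $U'\smallsetminus U^\eps$ that extend the given functions on $U\smallsetminus U^\eps$ and $U'\smallsetminus U'^\eps$. These are the labelings of the embedding. The identifications respect composition and disjoint union.
\end{proof}

\subsection{Expansions and isotopies}

\begin{lemma}\label{expiso}
An elementary expansion $U\subset U'$ is an isotopy equivalence.
\end{lemma}

\begin{proof}
Up to reflection, $U'\smallsetminus U=\rho\times[t,t')$, where the second factor is the $i$th coordinate. This set is closed in $U'$. It lies in the open star of $\rho\times\{t\}$, which is a box $Q\times(t'',t')$. Choose a smooth function $\chi\colon U'\to[0,1]$ that equals $1$ on $U'\smallsetminus U$ and has support in $Q\times(\frac{t''+t}2,t')$. The vector field $-\chi\,\partial_i$ has a flow for all positive times, through embeddings $U'\to U'$ that preserve $U$. After time $t'-t$ it carries $U'$ into $U$. This gives an isotopy inverse.
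\end{proof}

\begin{lemma}\label{digital}
Let $f$ be a collar function on an immersed manifold $\Omega$, and let $b>1$ and $\eta>0$. For every small enough $\delta>0$, there is an increasing family $(K^\delta_t)_{t\in[1,b]}$ of rectilinear open subsets of $\Omega$ such that
\[
\{f<t-\eta\}\subset K_t^\delta\subset\{f<t+\eta\},
\]
and such that each inclusion $K_s^\delta\subset K_t^\delta$ is a composite of elementary expansions.
\end{lemma}

\begin{proof}
By compactness, the following holds for small $\delta$. Each point of $\{f\le b\}$ is the center of a box of radius $3\delta$ on which $f$ varies by less than $\eta$. If moreover $f\ge1$ at that point, then some partial derivative of $f$ vanishes nowhere on the box.

Lift the cells of the grid $\delta\mathbb Z^n$ to $\Omega$, and call the $n$-dimensional ones cubes. Consider the finitely many cubes with center in $\{f\le b\}$. Order them by the value of $f$ at the center, breaking ties arbitrarily. For an initial segment $Q$, let $K(Q)$ be the union of the cells all of whose adjacent cubes belong to $Q$. This is a rectilinear open set. Put $K_t^\delta=K(Q_t)$, where $Q_t$ consists of the cubes with center in $\{f\le t\}$. The displayed inclusions hold.

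Now enlarge an initial segment by one cube $q$, whose center has $f\ge1$. After a reflection, $\partial_if>0$ on $q$ and its neighbors, for some $i$. Let $(c,c+\delta)$ be the $i$th factor of $q$. The new cells are those faces of $q$, including $q$, that have no adjacent cube later than $q$.

A face with $i$th factor $\{c+\delta\}$ is adjacent to $q+\delta e_i$, which is later than $q$. So it is not new. The other faces come in pairs $\rho\times(c,c+\delta)$ and $\rho\times\{c\}$. The cubes adjacent to the second are the cubes adjacent to the first, together with their translates by $-\delta e_i$. Each translate is earlier than the original. So one member of a pair is new if and only if the other is. Adding the new pairs in order of decreasing dimension is a sequence of elementary expansions.
\end{proof}

\begin{cor}\label{nbhd}
Let $N$ be a compact $n$-dimensional submanifold with boundary of an immersed manifold. Then $N$ has arbitrarily small rectilinear neighborhoods $K$ for which $\Int N\to K$ is an isotopy equivalence.
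\end{cor}

\begin{proof}
Restrict to the union of $N$ with a small open collar, and choose a collar function there with $N=\{f\le2\}$. With $\eta=\frac14$, Lemma \ref{digital} gives $\Int N\subset K_3^\delta\subset\{f<4\}\subset K^\delta_5$. Now apply Lemma \ref{expiso} and the 2-out-of-6 property.
\end{proof}

\begin{prop}\label{generate}
A functor $F$ on $\cR_n(S)$ that inverts elementary expansions inverts every morphism $U\to U'$ that is an isotopy equivalence.
\end{prop}

\begin{proof}
By the Yoneda embedding, we may assume that the target of $F$ has filtered colimits. Choose a core $N_0$ of $U$. The labeling of the morphism is a locally constant function on $U'\smallsetminus N_0$. It labels all rectilinear open sets $K$ with $N_0\subset K\subset U'$, and all inclusions among them. So $F$ is defined on the poset of these sets. For an open set $\Omega$ with $N_0\subset\Omega\subset U'$, put
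\[
\widehat F(\Omega):=\colim_{N_0\subset K\Subset\Omega}F(K),
\]
a filtered colimit over the relatively compact $K$. Then $\widehat F$ preserves increasing unions. By Lemma \ref{shrink}, it agrees with $F$ on $U$ and $U'$.

\emph{Step 1: if $N$ is a core of $\Omega$ and $N_0\subset\Int N$, then $\widehat F(\Int N)\to\widehat F(\Omega)$ is an equivalence.}
Choose a collar function on $\Omega$ with $N=\{f\le2\}$ and $N_0\subset\{f<\frac12\}$. Fix $b>2$. Apply Lemma \ref{digital} on $[1,b+1]$, with any $\eta\le\frac14$. An inclusion $K_s^\delta\subset K_t^{\delta'}$ with $s,t\le b$ extends to a chain
\[
K_s^\delta\subset K_t^{\delta'}\subset K^\delta_{b+1/2}\subset K^{\delta'}_{b+1}.
\]
So $F$ inverts it, by the 2-out-of-6 property. As $\eta\to0$, the sets $K_s^\delta$ supply final subdiagrams of the colimits defining both $\widehat F(\{f<2\})$ and $\widehat F(\{f<b\})$. Hence the map between these is an equivalence. Now let $b\to\infty$.

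\emph{Step 2.}
Choose a core $N$ of $U$ with $N_0\subset\Int N$, and a core $N'\supset N$ of $U'$. Let $j\colon U'\to U$ be an isotopy inverse to the inclusion. By isotopy extension, there is a diffeomorphism $\theta$ of $U'$ such that $\theta j$ is the identity on $N'$. Then $\Omega=\theta(U)$ contains $N'$. Since $j|_N$ is isotopic in $U$ to the inclusion, $j(N)$ is a core of $U$. So $N=\theta j(N)$ is a core of $\Omega$. Apply Step 1 and the 2-out-of-6 property to
\[
\Int N\subset\Int N'\subset\Omega\subset U'.
\]
We find that $\widehat F(\Int N)\simeq\widehat F(U')$. Step 1 also gives $\widehat F(\Int N)\simeq\widehat F(U)$, which completes the proof.
\end{proof}

\subsection{The localization theorem}

We use two known results.
\begin{enumerate}
\item[(L)] Suppose that for every $p$, all fibers of $\Fun([p],\cK)\to\Fun([p],\cK')$ are weakly contractible. Then $\cK\to\cK'$ is a localization at the morphisms that it inverts \cite{Hin16,Hin24}. This hypothesis is stable under base change.
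\item[(H)] Let $N$ be a compact $n$-manifold, each of whose components has nonempty boundary. Then the derivative $\Imm(N,\RR^n)\to\Fr(N)$ is a weak homotopy equivalence. This is the h-principle of Smale, Hirsch and Phillips \cite{Phi}.
\end{enumerate}

\begin{theorem}\label{localization}
The functor $\cR_n(S)\to\cM_n^\circ(S)$ is a localization at the elementary expansions. Every base change of it is a localization.
\end{theorem}

\begin{proof}
By Lemmas \ref{labels} and \ref{expiso} and Proposition \ref{generate}, it suffices to verify the hypothesis of (L) for $\cR_n\to\cM_n^\circ$.

Fix $M_\bullet\colon[p]\to\cM_n^\circ$. Passing to cores, we may assume that $M_i=\Int N_i$, where the $N_i$ are compact and $N_i\subset\Int N_{i+1}$. The framings are restricted from a framing $\xi$ of $N:=N_p$. Let $\cJ$ be the ordinary category of chains $K_0\to\dots\to K_p$ in $\cR_n$ and levelwise isotopy equivalences. For $K_\bullet\in\cJ$, let
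\[
E(K_\bullet)\subset\Emb(N,K_p)
\]
consist of the embeddings $e$ such that, for all $i$, we have $e(N_i)\subset K_i$ and $\Int N_i\to K_i$ is an isotopy equivalence. This is an open subspace. The restriction maps $\Emb(N_{i+1},K)\to\Emb(N_i,K)$ are Serre fibrations. So $E(K_\bullet)$ is the space of equivalences $M_\bullet\simeq K_\bullet$ in $\Fun([p],\Mfld_n)$.

Composition with the immersion of $K_p$ gives natural maps
\[
E(K_\bullet)\longrightarrow\Imm(N,\RR^n)\longrightarrow\Fr(N).
\]
The homotopy fiber over $\xi$ is the space of framed equivalences $M_\bullet\simeq K_\bullet$. These homotopy fibers classify a left fibration over $\cJ$, whose total category is the fiber of $\Fun([p],\cR_n)$ over $M_\bullet$. So the classifying space of that fiber is the homotopy fiber of $\colim_\cJ E\to\Fr(N)$ over $\xi$. By (H), it remains to show that
\[
\colim_{\cJ}E\longrightarrow\Imm(N,\RR^n)
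\]
is an equivalence.

Each map $E(K_\bullet)\to\Imm(N,\RR^n)$ is a local homeomorphism. Indeed, $N$ is compact and $g\colon K_p\to\RR^n$ is a local diffeomorphism, so an immersion close to $ge$ has a unique lift close to $e$. By Proposition \ref{etale}, it suffices to show that for each immersion $h$, the category $\cJ_h$ of pairs $(K_\bullet,e)$ with $ge=h$ is weakly contractible. We show that it is cofiltered.

Two parallel morphisms of $\cJ_h$ agree on $e(N)$. This set meets every component of $K_p$, so the morphisms are equal. Next, extend $h$ to an immersed manifold $\Omega\supset N$. Given finitely many objects of $\cJ_h$, each of their maps $e$ extends to an embedding over $\RR^n$ of a neighborhood of $N$ in $\Omega$. This carries a neighborhood of $N_i$ into $K_i$. Corollary \ref{nbhd} provides arbitrarily small rectilinear neighborhoods $K_i'$ of the $N_i$. If they are small enough, they form an object of $\cJ_h$ that maps to all the given ones.
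\end{proof}

\section{Enriched factorization homology}\label{s:fact}

We now combine Theorems \ref{invariance} and \ref{localization}. The definition and the proof of Theorem \ref{A} occupy \S\ref{ss:def}, and the comparisons occupy \S\ref{ss:comp}.

\subsection{The definition}\label{ss:def}

Let $\cC\in\Cat_n^\adj(\cV)$, let $S\to\iota\cC$ be a map from a set, and let $1\le k\le n$. By Theorems \ref{invariance} and \ref{localization}, the state sum $Z^k$ factors uniquely through $\cM_k^\circ(S)$. The factorization is uniquely symmetric monoidal \cite[Proposition 4.1.7.4]{HA}, and we denote it by $Z^k$ again.

\begin{definition}
The \bit{factorization homology} of $\cC$ is the left Kan extension of $Z^k$ along $\cM_k^\circ(S)\subset\cM_k(S)$:
\[
\int_M\cC:=\colim\Big(\cM_k^\circ(S)_{/M}\longrightarrow\cM_k^\circ(S)\xrightarrow{Z^k}\Cat_{n-k}(\cV)\Big).
\]
In dimension $0$ it is $Z^0$.
\end{definition}

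The slice category over $M\sqcup M'$ is the product of those over $M$ and $M'$. So this Kan extension is symmetric monoidal. The whole construction is natural in the pair $(\cC,S)$.

\begin{lemma}\label{puncture}
Let $M$ be a closed framed $k$-manifold, and let $S'\to S$ be a surjection. Let $\cP$ be the poset of $S'$-labeled finite subsets $\Pi\subset M$ that meet every component, ordered by reverse inclusion. Then the functor
\[
\cP\longrightarrow\cM_k^\circ(S)_{/M},\qquad\Pi\longmapsto M\smallsetminus\Pi,
\]
is final.
\end{lemma}

\begin{proof}
By Quillen's Theorem A, it suffices to show that for each $U\in\cM_k^\circ(S)$ the map
\[
\colim_{\Pi\in\cP}\Map(U,M\smallsetminus\Pi)\longrightarrow\Map(U,M)
\]
is an equivalence. This is a base change of the corresponding map without framings, so we ignore the framings. Let $N$ be a core of $U$. The target is the space of pairs $(e,\mu)$, where $e\colon N\to M$ is an embedding and $\mu$ is a labeling of $M\smallsetminus e(N)$ extending that of $\partial N$. The term indexed by $\Pi$ is the open subspace where $e(N)$ misses $\Pi$ and the labeling of $\Pi$ lifts $\mu$.

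Fix $(e,\mu)$. Since $U$ is open, each component of $M$ contains infinitely many points outside $e(N)$. Consider the subposet of those $\Pi$ whose subspace contains $(e,\mu)$. It is a product over the components of $M$. Each factor is opposite to the face poset of a join of infinitely many nonempty sets, namely the fibers of $S'\to S$ over the labels of these points. So the subposet is weakly contractible, and the Seifert--van Kampen theorem (see Appendix \ref{s:app}) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The values have adjoints by Observation \ref{hasadj} and Lemma \ref{closure}. Property (1) holds by definition. Property (2) follows from Definition \ref{statesum} and Observation \ref{props}(1). Property (3) is the case $S'=S$ of Lemma \ref{puncture}.

Conversely, (1) and (2) determine the functors on $\cR_k(S)$, by induction on $k$. By Theorem \ref{localization}, they determine them on $\cM_k^\circ(S)$. Given Lemma \ref{puncture} and monoidality, (3) says that they are left Kan extended from there.

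Finally, let $M$ be closed. Call a set over $\iota\cC$ \emph{full} if it meets every component. A surjection $S'\to S$ over $\iota\cC$ induces an equivalence on $\int_M\cC$, because by Lemma \ref{puncture} the same poset $\cP$ computes both sides. Any map $S_1\to S_2$ of full sets factors as $S_1\to S_1\sqcup S_2\to S_2$. The second map is a surjection, and the first is a section of a surjection over $\iota\cC$. So this map induces an equivalence too.

The category of full sets is nonempty and has binary coproducts, so it is weakly contractible. For the same reason, it is final in the category of all sets over $\iota\cC$. The colimit of $\int_M\cC$ over the latter category therefore agrees with its value for any full $S$. This colimit is natural in $\cC$ and in $M$.
\end{proof}

\subsection{Comparisons}\label{ss:comp}

\begin{proof}[Proof of Theorem \ref{B}(1)]
An object of $\cM_1^\circ(S)$ is a disjoint union of intervals $I_{x,y}$, with left end labeled $x$ and right end labeled $y$. A morphism to $I_{x,y}$ is an ordering of the intervals of the source in which adjacent labels match, beginning with $x$ and ending with $y$. So $\cM_1^\circ(S)$ is an ordinary category. It is the symmetric monoidal envelope of the operad whose algebras are enriched categories with set of objects $S$.

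We claim that the algebra $Z^1$ is $\cC$ flagged by $S$. By Observation \ref{props}(4), it suffices to treat the universal case, in which $\cV$ consists of presheaves on $\cM_1^\circ(S)$ and $\cC$ is tautological. There $Z^1(I_{x,y})=y^*x_!\uno=\hom(x,y)$ is representable. So $Z^1$ takes values in an ordinary category, and it suffices to check the generating operations. The map $\emptyset\to I_{x,x}$ induces the unit of $x_!\dashv x^*$, which is the identity of $x$. The map $I_{x,y}\sqcup I_{y,z}\to I_{x,z}$ induces the counit of $y_!\dashv y^*$, which is composition. This proves the claim.

The nonempty objects are final in $\cM_1^\circ(S)_{/S^1}$. Indeed, those under a labeled empty manifold form the paracyclic category, which is weakly contractible. A nonempty object amounts to a disk-refinement of $S^1$ with vertices labeled by $S$: its intervals are the edges, and the complementary arcs are the vertices. This identification is equivariant for rotations. By the claim, our diagram is the tensor product of hom-objects over the edges, with structure maps given by composition and units. This is the paracyclic diagram whose colimit defines factorization homology over $S^1$ in \cite{AFMR}.
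\end{proof}

For an $\EE_n$-algebra $A$, the functor $M\mapsto\int_MA$ is symmetric monoidal and is left Kan extended from disjoint unions of disks. It satisfies \bit{excision}: it takes a collar-gluing $M_-\cup_{N\times\RR}M_+$ to the relative tensor product over its value on $N\times\RR$ \cite{AF15,AFT}. We write $\fB R$ for the one-object category of an algebra $R$.

\begin{lemma}\label{excisive}
Let $H\colon\cM_{k+1}\to\cW$ be a symmetric monoidal functor that satisfies excision. Then there is an equivalence
\[
\big\langle\fB H(U_\bullet\times\RR)\big\rangle\simeq H(U)
\]
of symmetric monoidal functors of $U\in\cR_{k+1}$, where $U_\bullet$ is the zigzag of slices.
\end{lemma}

\begin{proof}
Let $U^{\le t}$ be the immersed manifold that agrees with $U$ below height $t$ and with the cylinder on $U_t$ from there on. It depends only on the cell of $P_\Gamma$ containing $t$. For $t\in\Gamma$, with adjacent intervals $t_-$ and $t_+$, there are inclusions over $\RR^{k+1}$
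\[
U^{\le t_-}\supset U^{\le t}\subset U^{\le t_+}.
\]
This is a strict functor of $U$ and of the cell, compatible with refinement and disjoint union. The cylindrical end makes $H(U^{\le t})$ a right module over $H(U_t\times\RR)$, naturally in these data. So we obtain a lift of the zigzag $\fB H(U_\bullet\times\RR)$ to $\cE$. It begins at the unit and ends at $H(U)$. By Construction \ref{contract}, it remains to show that it is horizontal.

The inclusion $U^{\le t}\subset U^{\le t_-}$ is an isotopy equivalence, as one sees by compressing the cylinder to below height $t$. So the left-pointing arrows are cartesian. Up to isotopy equivalence, $U^{\le t_+}$ is the collar-gluing of $U^{\le t}$ and $U_{t_+}\times\RR$ along $U_t\times\RR$. By excision,
\[
H(U^{\le t})\otimes_{H(U_t\times\RR)}H(U_{t_+}\times\RR)\xrightarrow{\ \simeq\ }H(U^{\le t_+}).
\]
So the right-pointing arrows are cocartesian.
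\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(2)]
In $\fB^nA$, every $k$-morphism with $k<n$ is equivalent to an identity, so $\fB^nA$ has adjoints. Take $S$ to be a point. Define symmetric monoidal functors
\[
H_k\colon\cM_k\longrightarrow\Cat_{n-k}(\cV),\qquad H_k(M)=\fB^{n-k}\int_{M\times\RR^{n-k}}A .
\]
By Dunn additivity, $H_k(M)=\fB H_{k+1}(M\times\RR)$. Each $H_k$ satisfies excision, since $\fB^{n-k}$ is symmetric monoidal and preserves geometric realizations. We have $Z^0\simeq H_0$. By Lemma \ref{excisive} and induction, $Z^k\simeq H_k$ on $\cR_k$ for all $k$. By Theorem \ref{localization}, $Z^n\simeq H_n$ on $\cM_n^\circ$. Finally, $H_n$ is left Kan extended from disks, and hence from $\cM_n^\circ$.
\end{proof}

\section{Frobenius maps}\label{s:frob}

Fix a finite group $G$. We show that diagonal maps in $\cV$ make factorization homology contravariant for $G$-covers. This includes Theorem \ref{C}, as well as a version for cartesian enrichment.

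\subsection{Diagonals}

\begin{definition}
A \bit{diagonal} on $\cV$ consists of an accessible lax symmetric monoidal functor $T\colon\Fun(BG,\cV)\to\cV$, together with a lax symmetric monoidal transformation
\[
\Delta_Q\colon X\longrightarrow T(X^{\otimes Q})
\]
that is natural in the $G$-torsor $Q$.
\end{definition}

\begin{example}\label{tate}
\begin{enumerate}
\item If $\cV$ is cartesian, take $T=(-)^{hG}$ with the usual diagonal.
\item For spectra and $G=C_p$, take $T=(-)^{tC_p}$. The functor $X\mapsto(X^{\otimes Q})^{tC_p}$ is exact and lax symmetric monoidal. The space of lax symmetric monoidal transformations to it from the identity is contractible, and consists of the Tate diagonal \cite[Propositions III.1.1 and III.3.1]{NS}. So the Tate diagonal is natural in $Q$.
\end{enumerate}
\end{example}

\begin{construction}\label{delta}
Let $Q$ be a finite set and $\cD\in\Cat(\cW)$. The tensor power $\cD^{\otimes Q}$ arises from the external power, which is enriched in $\cW^Q$ and has objects $(\iota\cD)^Q$, by change of enrichment along $\otimes\colon\cW^Q\to\cW$. Restricting its objects along $\iota\cD\to(\iota\cD)^Q$ gives the change of enrichment of $\cD$ along $(-)^{\otimes Q}$. So there is a functor $((-)^{\otimes Q})_*\cD\to\cD^{\otimes Q}$, natural in $Q$ and symmetric monoidal in $\cD$.

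Now let $\cC\in\Cat_n(\cV)$, and let $\cC^{[Q]}$ be its change of enrichment along $(-)^{\otimes Q}\colon\cV\to\cV$. Iterating the above gives a functor
\[
\delta_Q\colon\cC^{[Q]}\longrightarrow\cC^{\otimes Q},
\]
natural in $Q$ and symmetric monoidal in $\cC$. It is the diagonal on $k$-morphisms for $k<n$, and the identity on the objects of $n$-morphisms.
\end{construction}

\subsection{The Frobenius}

Let $\cM_n^G(S)\to\cM_n(S)$ be the right fibration of principal $G$-bundles $\widetilde M\to M$. The total space inherits a framing and a labeling, so it is an object of $\Fun(BG,\cM_n(S))$. Theorem \ref{C} is the following result applied to Example \ref{tate}(2).

\begin{theorem}
Let $(T,\Delta)$ be a diagonal on $\cV$, and let $\cC\in\Cat_n^\adj(\cV)$. There is a transformation
\[
\int_M\cC\longrightarrow T\Big(\int_{\widetilde M}\cC\Big)
\]
of functors on $\cM_n^G(S)$, natural in $(\cC,S)$. For $M=\RR^n$ it is the diagonal of $\End^n(x)$.
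\end{theorem}

\begin{proof}
Let $\cV'$ be the category of triples $(X,Y,X\to TY)$, with $X\in\cV$ and $Y\in\Fun(BG,\cV)$. Colimits and tensor products are formed componentwise. So $\cV'$ is presentably symmetric monoidal, and its two projections are symmetric monoidal and preserve colimits. The diagonal defines symmetric monoidal functors
\[
N_Q\colon\cV\longrightarrow\cV',\qquad X\longmapsto(X,X^{\otimes Q},\Delta_Q),
\]
natural in the torsor $Q$.

Let $\Inj_G(S)$ be the category of finite free $G$-sets and equivariant injections, with a $G$-invariant labeling of the complement. As a symmetric monoidal category, it is freely generated by the groupoid of torsors $Q$ together with a natural map $\emptyset\to Q$ for each $x\in S$. So the objects $(N_Q)_*\cC$, pointed by $S$, define a symmetric monoidal functor $\Inj_G(S)\to\Cat_n(\cV')$. Applying Construction \ref{contract} $n$ times gives a functor
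\[
\Zig^n(\Inj_G(S))\longrightarrow\cV',\qquad\widetilde U\longmapsto\big(X(\widetilde U),\ Y(\widetilde U),\ X(\widetilde U)\to TY(\widetilde U)\big).
\]
By Observation \ref{props}(4), we have $X(\widetilde U)\simeq Z^n(\widetilde U/G)$. For the same reason, $Y(\widetilde U)$ is the $n$-fold contraction for the functor $\Inj_G(S)\to\Fun(BG,\Cat_n(\cV))$ generated by $Q\mapsto\cC^{[Q]}$. Construction \ref{delta} maps this functor to the one generated by $Q\mapsto\cC^{\otimes Q}$, whose $n$-fold contraction is $Z^n(\widetilde U)$. We obtain a natural composite
\[
Z^n(\widetilde U/G)\longrightarrow TY(\widetilde U)\longrightarrow TZ^n(\widetilde U).
\]
When $\widetilde U/G$ is a box, the first map is $\Delta_Q$ and the second is the identity.

A finite cover of a rectilinear manifold is rectilinear. So $\Zig^n(\Inj_G(S))$ is the pullback of $\cR_n(S)$ along $\cM_n^G(S)\to\cM_n(S)$. By Theorem \ref{localization}, it localizes to the category of $G$-bundles over open manifolds. Our transformation therefore descends uniquely to that category. Since $\cM_n^G(S)\to\cM_n(S)$ is a right fibration, the functor $(\widetilde M\to M)\mapsto\int_M\cC$ is left Kan extended from there. So the transformation extends uniquely to $\cM_n^G(S)$.
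\end{proof}

\begin{remark}
Let $M$ be closed. We have $\int_M\uno\simeq\uno$, since for $S$ a point the indexing category has an initial object. So the objects $\uno\to\cC$ determine a map
\[
\iota\cC\longrightarrow\Map\Big(\uno,\int_M\cC\Big).
\]
By naturality, it is invariant under framed diffeomorphisms and compatible with the Frobenius maps. For $M=S^1$ it sends an object to the class of its identity, as the Dennis trace does.
\end{remark}

\appendix

\section{\'Etale covers}\label{s:app}

We use the Seifert--van Kampen theorem in the form of \cite[Theorem A.3.1]{HA}. It concerns a functor from a small ordinary category to the poset of open subsets of a space $Y$. If for each $y\in Y$ the full subcategory of objects whose open set contains $y$ is weakly contractible, then the colimit of these open sets is equivalent to $Y$. The following variant was needed in Theorem \ref{localization}.

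\begin{prop}\label{etale}
Let $\cJ$ be a small ordinary category, and let $E$ be a functor from $\cJ$ to spaces equipped with a local homeomorphism to $Y$. For $y\in Y$, let $\cJ_y$ be the category of pairs $(j,e)$ with $e\in E(j)$ lying over $y$. If every $\cJ_y$ is weakly contractible, then $\colim_\cJ E\to Y$ is an equivalence.
\end{prop}

\begin{proof}
Let $\cJ'$ be the category of pairs $(j,O)$, where $O\subset E(j)$ is an open subset that maps injectively to $Y$. A morphism is a map $j\to j'$ that carries $O$ into $O'$. The functor $\cJ'\to\cJ$ is a cocartesian fibration, with pushforward given by taking images.

For fixed $j$, the sets $O$ containing a given point of $E(j)$ form a cofiltered poset. By the Seifert--van Kampen theorem, the colimit of all the $O$ is $E(j)$. Hence $\colim_{\cJ'}O\simeq\colim_\cJ E$.

Now regard each $O$ as an open subset of $Y$. The full subcategory of $\cJ'$ on those containing $y$ maps to $\cJ_y$ by a cocartesian fibration with cofiltered fibers. So it is weakly contractible. The Seifert--van Kampen theorem now gives $\colim_{\cJ'}O\simeq Y$.
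\end{proof}

\end{document}
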